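\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\oGr}{\widetilde{\mathrm{Gr}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\title{Stable complex and almost complex structures on compact symmetric spaces}
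\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of deciding which compact symmetric spaces
admit an almost complex or a stable complex structure, with no
invariance assumed. For simply connected spaces of inner type the
stable problem was solved by Gauduchon, Moroianu and Semmelmann. We
solve it for simply connected spaces of outer type and for irreducible
spaces with arbitrary fundamental group. In particular, an
irreducible symmetric space of compact type is almost complex if and
only if it is Hermitian symmetric, the sphere $S^6$, or a Lie group of
even dimension. The main obstruction is a mod $2$ index on
nine-dimensional manifolds mapped into the given space. We compute it
by the fixed point formula on homogeneous spaces of dimension eight
and Euler characteristic three. As an application we determine the
simply connected compact symmetric spaces which carry a contact
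structure.
\end{abstract}

\maketitle

\section{Introduction}

The existence of an invariant almost complex structure on a
homogeneous space can be read off from its isotropy representation.
When invariance is not required the question becomes topological, and
for compact symmetric spaces it has been studied since the early
1950s. Borel and Serre~\cite{BS} proved that $S^2$ and $S^6$ are the
only almost complex spheres. The quaternionic projective spaces were
excluded by Hirzebruch~\cite{Hi} and Massey~\cite{Ma}, and the Cayley
plane by Borel and Hirzebruch~\cite{BH}. Hsiang and
Szczarba~\cite{HS} studied the quaternionic Grassmannians.
Sankaran~\cite{Sa} and Tang~\cite{Ta} treated the oriented real
Grassmannians, apart from some undecided cases, and Tang settled the
unoriented ones.

A general method was found by Gauduchon, Moroianu and
Semmelmann~\cite{GMS}. They observed that a stable complex structure
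forces the indices of certain twisted Dirac operators to be even, and
they found homogeneous operators of odd index. This settled all simply
connected symmetric spaces $G/K$ of \emph{inner type}, $\rk G=\rk K$,
except for one space of the group $E_7$, which was dealt with by
Moroianu and Semmelmann~\cite{MS}. The method gives no information for
the spaces of \emph{outer type}, $\rk G>\rk K$. There a maximal torus
of $G$ has no fixed points, so all rational characteristic numbers of
homogeneous bundles vanish. The stably parallelizable spaces among
these are known from the work of Singhof and Wemmer~\cite{SW}. As far
as we know, the existence of stable complex structures has remained
undecided for the series $SU(2n)/SO(2n)$ and $SU(2n)/Sp(n)$ and for the
two outer spaces of the group $E_6$.

In this paper we complete the classification. We prove that a simply
connected compact symmetric space is stably complex if and only if it
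is a product of Hermitian symmetric spaces, spheres, Lie groups and
copies of $SU(4)/SO(4)$ (Theorem~\ref{sc}). We also treat the
irreducible spaces which are not simply connected, and obtain the full
list of stably complex irreducible symmetric spaces of compact type
(Theorem~\ref{irr}). It follows that such a space is almost complex
if and only if it is Hermitian symmetric, $S^6$, or a Lie group of even
dimension (Theorem~\ref{ac}).

We use the parity of an index, as in~\cite{GMS}, but we do not compute
it on the symmetric space itself. We map into the space the total
space of a bundle over the circle with eight-dimensional spin fibre.
The index is then a real virtual bundle over the circle, and a stable
complex structure would make it orientable. For the spaces of outer
type the maps come from families of closed geodesics, of the kind used
by Bott~\cite{Bo} in the proof of the periodicity theorem. The
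computation reduces to three homogeneous spaces of Euler
characteristic three. They have the same weights at the fixed points
of a maximal torus, so one sum over the Weyl group serves for all of
them.

As applications we determine which simply connected compact symmetric
spaces are contact, and which of those with zero Euler characteristic
are almost complex. We do not decide which products of
even-dimensional spheres with Hermitian symmetric spaces are almost
complex. These are all stably complex, and for them the question is an
arithmetic one about the top Chern class; see~\cite{CT} and~\cite{LY}.

\section{Obstructions to stable complex structures}

\subsection{General setting.}
Denote by $r\colon K(B)\to KO(B)$ the realification homomorphism of a
connected finite complex $B$.

\begin{defn}
A real vector bundle $\xi$ over $B$ is \emph{stably complex} if
$\xi\oplus\R^k$ admits a complex structure for some $k\geqslant 0$.
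Equivalently, $\xi-\rk\xi$ lies in the image of $r$. A manifold is
stably complex if its tangent bundle is.
\end{defn}

We use the following facts without further comment. A stably complex
bundle is orientable, and its pull-backs are stably complex. If two of
the bundles $\xi$, $\xi'$, $\xi\oplus\xi'$ are stably complex, then so
is the third. Consequently a finite covering of a stably complex
manifold is stably complex, and a product of manifolds is stably
complex if and only if each factor is.

For a closed spin manifold $Y$ of dimension $8$ and $\xi\in KO(Y)$ put
\[
\ind_Y(\xi)=\big\langle \hat A(Y)\ch(\xi\otimes\C),[Y]\big\rangle\;.
\]
This is the index of the Dirac operator twisted by $\xi$, so it is an
integer~\cite{AS}.

\subsection{Bundles over the circle.}
Let $Z$ be a closed spin manifold of dimension $8$, and let the group
$\Z/2$ act on $Z$ and on its spin structure. We let $\Z/2$ act on
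$S^1$ by the antipodal map and form the fibre bundle
\[
p\colon W=Z\times_{\Z/2}S^1\longrightarrow \R P^1\;.
\]
An equivariant real vector bundle $\zeta$ over $Z$ gives the bundle
$\zeta_W=\zeta\times_{\Z/2}S^1$ over $W$. Denote by $\varepsilon$ the
sign representation of $\Z/2$ and by $\mu$ the associated M\"obius
bundle over $\R P^1$.

\begin{prop}\label{torus}
Let $a+b\varepsilon$ be the equivariant index of the Dirac operator on
$Z$ twisted by $\zeta-\rk\zeta$. If $\zeta_W$ is stably complex, then
$a$ and $b$ are even.
\end{prop}
\begin{proof}
The tangent bundle along the fibres of $p$ is a spin bundle of rank
$8$. The Thom classes of~\cite{ABS} therefore define Gysin
homomorphisms
\[
p_!\colon KO(W)\to KO(\R P^1)\;,\qquad p_!\colon K(W)\to K(\R P^1)\;.
\]
For a spin bundle of rank divisible by $8$ the complex Thom class is
the complexification of the real one. Since
$r(x\cdot(y\otimes\C))=r(x)\cdot y$, the Thom isomorphisms commute
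with $r$, and hence $p_!\,r=r\,p_!$.

Embed $Z$ equivariantly in a spin representation of $\Z/2$ of
dimension divisible by $8$. The Thom isomorphisms and the collapsing
map define the topological index $KO_{\Z/2}(Z)\to RO(\Z/2)$. Under the
isomorphism $RO(\Z/2)\cong R(\Z/2)$ given by complexification, it
becomes the equivariant index of the twisted Dirac operator~\cite{AS}.
Applying $-\times_{\Z/2}S^1$ to the same embedding, Thom classes and
collapsing map, we obtain the homomorphism $p_!$. Therefore
\[
p_!(\zeta_W-\rk\zeta)=a+b\mu\;.
\]
If $\zeta_W$ is stably complex, this element lies in $r(K(\R P^1))$.
Then its rank $a+b$ is even, and its first Stiefel--Whitney class
$b\,w_1(\mu)$ is zero. Thus $a$ and $b$ are even.
\end{proof}

\begin{cor}\label{test}
Let $Y$ be a closed spin manifold of dimension $8$ with
$\ind_Y(1)=0$, and let $\xi$ be a real vector bundle over $Y$ such
that $\ind_Y(\xi)$ is odd. Then none of the following bundles is
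stably complex:
\begin{itemize}
\item[(a)] the bundle $\xi$;
\item[(b)] the bundle $\xi'\oplus(\xi\otimes\mu)$ over
$Y\times\R P^1$, where $\xi'$ is any real vector bundle over $Y$;
\item[(c)] the pull-back of $\xi$ to $\widetilde Y\times_{\Z/2}S^1$,
where $\widetilde Y\to Y$ is a double covering.
\end{itemize}
\end{cor}
\begin{proof}
For (a) and (b) take $Z=Y$ with the trivial action, so that
$W=Y\times\R P^1$. For $\zeta=\xi$ we have $a=\ind_Y(\xi)$, and for
$\zeta=\xi'\oplus(\xi\otimes\varepsilon)$ we have $b=\ind_Y(\xi)$.
For (c) take $Z=\widetilde Y$, and pull back to it the spin structure
and the bundle $\xi$. The invariant twisted spinors on $\widetilde Y$
are the twisted spinors on $Y$, so $a=\ind_Y(\xi)$. In each case
Proposition~\ref{torus} applies.
\end{proof}

\begin{rem}
Part (a) is a special case of the obstruction of~\cite{GMS}.
\end{rem}

\section{Three homogeneous spaces of Euler characteristic three}

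We write $\Gr_k(\R^n)$ and $\oGr_k(\R^n)$ for the Grassmannians of
unoriented and of oriented $k$-planes, and $\gamma$ for the
tautological bundle. We apply Corollary~\ref{test} to the manifolds
\begin{equation}\label{three}
\HH P^2\;,\qquad \Gr_2(\R^6)\;,\qquad G_2/SO(4)\;.
\end{equation}

\subsection{The weights at the fixed points.}
Let $H\subset G$ be compact connected Lie groups with a common maximal
torus $T$, and let $\pm\alpha_1,\ldots,\pm\alpha_n$ be the roots of
$G$ which are not roots of $H$. We orient $G/H$ by
$\alpha_1,\ldots,\alpha_n$. The fixed points of $T$ on $G/H$ are
indexed by $W_G/W_H$, and the weights at the point $w$ are
$w(\alpha_1),\ldots,w(\alpha_n)$; see~\cite{BH} and~\cite{BT}. For a
$W_H$-invariant homogeneous polynomial $P$ of degree $n$, regarded as
a characteristic class of the bundle $G\to G/H$, the localization
formula~\cite{AB} gives
\begin{equation}\label{weyl}
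\langle P,[G/H]\rangle=\sum_{w\in W_G/W_H}
w\Big(\frac{P}{\alpha_1\cdots\alpha_n}\Big)\;.
\end{equation}

For $\HH P^2=Sp(3)/(Sp(1)\times Sp(2))$ and for
$\oGr_2(\R^6)=SO(6)/(SO(2)\times SO(4))$ we can take as
$\alpha_1,\ldots,\alpha_4$ the roots
\begin{equation}\label{weights}
x_1+x_2\;,\quad x_1-x_2\;,\quad x_1+x_3\;,\quad x_1-x_3\;.
\end{equation}
The roots of $G_2$ are $\pm x_i$ and $\pm(x_i-x_j)$, where
$x_1+x_2+x_3=0$, and those of its subgroup $SO(4)$ are $\pm x_1$ and
$\pm(x_2-x_3)$. Since $x_1+x_2=-x_3$ and $x_1+x_3=-x_2$, the
list~\eqref{weights} serves for $G_2/SO(4)$ as well. The
seven-dimensional representation of $G_2$ restricts to $SO(4)$ as a sum
$\R^3\oplus\R^4$, where the first summand has weights $0,\pm x_1$. It
defines an oriented subbundle $V$ of rank $3$ in the trivial bundle
$\R^7$ over $G_2/SO(4)$, with $p_1(V)=x_1^2$.

\subsection{The indices.}

\begin{prop}\label{indices}
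Each manifold $Y$ in~\eqref{three} is spin and, suitably oriented,
satisfies
\[
\ind_Y(1)=0\;,\qquad \ind_Y(TY)=-1\;.
\]
For $Y=G_2/SO(4)$ we also have $\ind_Y\big((V-3)^2\big)=1$.
\end{prop}
\begin{proof}
Half the sum of the weights~\eqref{weights} is the character $2x_1$.
Hence the isotropy representations of $\HH P^2$ and $G_2/SO(4)$ lift
to $Spin(8)$. For $Y=\Gr_2(\R^6)$ we have
$TY\oplus(\gamma\otimes\gamma)\cong 6\gamma$. Both
$w(\gamma\otimes\gamma)$ and $w(6\gamma)$ are equal to
$1+w_1(\gamma)^2$ in degrees at most $2$, so $w_1(Y)=w_2(Y)=0$.

Put $y_i=x_i^2$, and let $P(y_1,y_2,y_3)$ be a quadratic form which is
symmetric in $y_2$ and $y_3$. For $\HH P^2$ and $G_2/SO(4)$ the three
cosets in~\eqref{weyl} are represented by the cyclic permutations of
$x_1,x_2,x_3$, so
\begin{equation}\label{cyc}
\langle P,[Y]\rangle=\sum_{\mathrm{cyclic}}
\frac{P(y_1,y_2,y_3)}{(y_1-y_2)(y_1-y_3)}\;.
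\end{equation}
For $\oGr_2(\R^6)$ there are six cosets, and each term
of~\eqref{cyc} occurs twice. Hence~\eqref{cyc} gives the Pontryagin
numbers of $\Gr_2(\R^6)$ too. By Lagrange interpolation, the cyclic
sum of $y_1^j/((y_1-y_2)(y_1-y_3))$ is $0$ for $j=0,1$ and is $1$ for
$j=2$.

Let $u=y_1+y_2+y_3$ and $v=y_1^2+y_2^2+y_3^2$. The sums of the second
and of the fourth powers of the weights~\eqref{weights} are
\[
p_1=2y_1+2u\;,\qquad p_1^2-2p_2=-10y_1^2+12uy_1+2v\;.
\]
Therefore $p_1^2[Y]=4$ and $(p_1^2-2p_2)[Y]=-10$, so that $p_2[Y]=7$.
This gives
\[
\ind_Y(1)=\frac{7p_1^2-4p_2}{5760}[Y]=0\;,\qquad
\ind_Y(TY)=8\ind_Y(1)+\Big(\frac{p_1^2-2p_2}{12}-\frac{p_1^2}{24}\Big)[Y]=-1\;.
\]
Finally, the lowest term of $\ch((V-3)\otimes\C)$ is $p_1(V)=y_1$.
Thus $\ind_Y((V-3)^2)=\langle y_1^2,[Y]\rangle=1$.
\end{proof}

\section{Families of closed geodesics}

Let $G$ be a simply connected compact Lie group with an involution
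$\theta$, let $K$ be its group of fixed points, and let
$\mathfrak g=\kk\oplus\pp$ be the decomposition into eigenspaces of
$\theta$. The tangent bundle of $X=G/K$ is $G\times_K\pp$.

Let $Y\subset\pp$ be an orbit of $K$ such that $\exp A\in K$ for
$A\in Y$. Then the geodesics with initial vectors in $Y$ are closed,
and they define a map
\[
f\colon Y\times\R/\Z\longrightarrow X\;,\qquad f(A,t)=\exp(tA)K\;.
\]
We have $\exp A=\theta(\exp A)=\exp(-A)$, so $\Ad(\exp A)$ is an
involution of $\pp$. Its eigenspaces for the eigenvalues $\pm1$ form
two vector bundles $\pp_{\pm}$ over $Y$. We identify $\R/\Z$ with
$\R P^1$.

\begin{lem}\label{geod}
There is an isomorphism $f^*TX\cong\pp_+\oplus(\pp_-\otimes\mu)$.
\end{lem}
\begin{proof}
The map $(A,t,v)\mapsto[\exp(tA),v]$ trivializes the pull-back of
$G\times_K\pp$ to $Y\times[0,1]$. At $t=1$ we have
$[\exp A,v]=[1,\Ad(\exp A)v]$. So the two ends are glued by $+1$ on
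$\pp_+$ and by $-1$ on $\pp_-$.
\end{proof}

\begin{prop}\label{six}
The spaces $SU(6)/SO(6)$ and $SU(6)/Sp(3)$ are not stably complex.
\end{prop}
\begin{proof}
Let $j$ be an antiunitary map of $\C^6$ with $j^2=1$ in the first case
and $j^2=-1$ in the second, and put $\theta(g)=jgj^{-1}$. Then $K$ is
$SO(6)$ or $Sp(3)$. The space $\pp$ consists of the operators $iB$,
where $B$ is Hermitian, has trace zero and commutes with $j$.

For a $j$-invariant complex plane $E\subset\C^6$, let $A_E$ be the
operator which is equal to $2\pi i$ on $E$ and to $-\pi i$ on
$E^{\perp}$. It has trace zero and lies in $\pp$. These operators form
an orbit $Y$ of $K$, which is $\Gr_2(\R^6)$ in the first case and
$\HH P^2$ in the second. The operator $\exp A_E$ is equal to $1$ on $E$
and to $-1$ on $E^\perp$, so it lies in $K$.

The fibre of $\pp_-$ at $E$ consists of those $iB\in\pp$ for which $B$
maps $E$ to $E^\perp$ and $E^\perp$ to $E$. By restriction of $B$ to
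$E$ it is identified with the space $\Hom_j(E,E^\perp)$ of linear maps
commuting with $j$. This is the tangent space to $Y$ at $E$, so
$\pp_-\cong TY$. By Lemma~\ref{geod}, Proposition~\ref{indices} and
Corollary~\ref{test}(b), the bundle $f^*TX$ is not stably complex.
\end{proof}

\begin{rem}
The cohomology of $SU(6)/Sp(3)$ lies in degrees $0,5,9,14$, and all its
Stiefel--Whitney and Pontryagin classes vanish. So these classes do not
detect the obstruction of Proposition~\ref{six}.
\end{rem}

\section{Symmetric spaces of outer type}

By Cartan's classification~\cite{He}, the irreducible simply connected
compact symmetric spaces of outer type are the simple Lie groups, the
odd-dimensional spheres, the space $SU(4)/SO(4)\cong\oGr_3(\R^6)$ and
the spaces listed in the next theorem. Recall that
$SU(4)/Sp(2)\cong S^5$.

\begin{thm}\label{outer}
None of the following spaces is stably complex:
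\begin{itemize}
\item $SU(n)/SO(n)$ for $n=3$ and for $n\geqslant5$;
\item $SU(2n)/Sp(n)$ for $n\geqslant3$;
\item $\oGr_k(\R^{k+l})$ for odd $k\geqslant3$ and odd $l\geqslant5$;
\item $E_6/PSp(4)$ and $E_6/F_4$.
\end{itemize}
\end{thm}

We prove it in the three subsections below.

\subsection{The quotients of the unitary groups.}
Let first $X=SU(n)/SO(n)$ with odd $n\geqslant3$. Here the well known
argument for the Wu manifold applies. We have
$\pi_2(X)\cong\pi_1(SO(n))=\Z/2$, so $H^2(X;\Z)=0$, and a stable
complex structure would force $w_2(X)=0$. The generator of
$\pi_1(SO(n))$ is the circle of rotations of a coordinate plane. Its
non-zero weights on the symmetric matrices of trace zero are $2$, taken
once, and $1$, taken $n-2$ times. Their sum $n$ is odd, so $w_2(X)$ is
non-zero on the generator of $\pi_2(X)$.

Let now $X$ be $SU(2n)/SO(2n)$ or $SU(2n)/Sp(n)$ with $n\geqslant3$.
We describe it by an antiunitary map $j$ of $\C^{2n}$, as in
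Proposition~\ref{six}, and choose a $j$-invariant orthogonal
decomposition $\C^{2n}=\C^6\oplus\C^{2n-6}$. It gives an embedding of
$X_0=SU(6)/K_0$ in $X$, where $K_0$ is $SO(6)$ or $Sp(3)$. As a
representation of $K_0$, the space $\pp$ is the sum of the isotropy
representation of $X_0$, a trivial representation and
$\Hom_j(\C^6,\C^{2n-6})$. In both cases there is a linear operator on
$\C^{2n-6}$ which commutes with $j$ and has square $-1$. Composition
with it is a $K_0$-invariant complex structure on the last summand.
Thus $TX|_{X_0}$ is the sum of $TX_0$ and a stably complex bundle. By
Proposition~\ref{six}, $X$ is not stably complex.

\subsection{Grassmann manifolds.}
Let $X=\oGr_k(\R^{k+l})$ with $k,l$ as in the theorem, and let
$Y=G_2/SO(4)$. The subbundle
\[
V\oplus\R^{k-3}\subset\R^7\oplus\R^{k-3}\oplus\R^{l-4}
\]
defines a map $f\colon Y\to X$. Put $\nu=V-3\in KO(Y)$. Since
$TX\cong\gamma\otimes\gamma^\perp$, we have
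\[
f^*TX=(k+\nu)(l-\nu)=kl+(l-k)\nu-\nu^2\;.
\]
By Proposition~\ref{indices}, $\ind_Y(f^*TX)=(l-k)\ind_Y(\nu)-1$. This
number is odd, because $l-k$ is even. By Corollary~\ref{test}(a), $X$
is not stably complex.

\subsection{The quotients of the group $E_6$.}
Let $G$ be the simply connected compact group $E_6$. Let
$SU(2)\subset G$ be the subgroup which corresponds to the highest root.
The roots orthogonal to the highest root form a system of type $A_5$,
spanned by five of the simple roots. They define a subgroup $SU(6)$
which commutes with $SU(2)$. In the orthogonal decomposition
\begin{equation}\label{e6}
\mathfrak e_6=\su(6)\oplus\su(2)\oplus\mm\;,
\end{equation}
the roots occurring in $\mm$ take the values $\pm1$ on the coroot of
the highest root. Hence $-1\in SU(2)$ acts on $\mm$ as $-1$.

The space $X=E_6/PSp(4)$ is defined by the Chevalley involution
$\theta$, which is $-1$ on the Cartan subalgebra. The space
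$X=E_6/F_4$ is defined by the diagram involution $\theta$. Both
involutions preserve~\eqref{e6}. They restrict to the Chevalley
involution and to the diagram involution of $SU(6)$, whose groups
$K_0$ of fixed points are $SO(6)$ and $Sp(3)$ respectively. We obtain a
map $X_0=SU(6)/K_0\to X$. The pull-back of $TX$ is associated with the
representation of $K_0$ on
\[
\pp=(\pp\cap\su(6))\oplus(\pp\cap\su(2))\oplus(\pp\cap\mm)\;.
\]
The first summand gives $TX_0$, and the second is trivial. Every
automorphism of $SU(2)$ is inner, so $\theta$ fixes a circle in $SU(2)$
pointwise. This circle contains an element $g$ with $g^2=-1$. The
operator $\Ad(g)$ commutes with $\theta$ and with $K_0$, so it is an
invariant complex structure on the third summand. By
Proposition~\ref{six}, $X$ is not stably complex. This completes the
proof of Theorem~\ref{outer}. \qed

\section{Quotients of Hermitian symmetric spaces}

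Let $N=G/K$ be an irreducible Hermitian symmetric space of compact
type. It is the adjoint orbit of an element $A$ which spans the centre
of $\kk$, and $K$ is the stabilizer of $A$. An element of $G$ which
normalizes $K$ sends $A$ to $\pm A$. So there is a closed subgroup
$K'\neq K$ with identity component $K$ only when $-A\in N$, and then
$G/K'=N/\pm$. The condition $-A\in N$ holds exactly for the spaces
\[
\oGr_2(\R^n)\ \ (n\geqslant5)\;,\quad \Gr_m(\C^{2m})\;,\quad
SO(4m)/U(2m)\;,\quad Sp(n)/U(n)\;,\quad E_7/(E_6\cdot U(1))\;.
\]
The map $A\mapsto-A$ changes the sign of the invariant symplectic form.
Hence $N/\pm$ is orientable if and only if $\dim_{\C}N$ is even.

\begin{thm}\label{quot}
None of the spaces $N/\pm$ is stably complex.
\end{thm}
\begin{proof}
The space of the group $E_7$ has complex dimension $27$, so its
quotient is not orientable. We consider the four series in turn.

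1. For $N=\oGr_2(\R^n)$ the quotient is $\Gr_2(\R^n)$, and the result
is due to Tang~\cite{Ta}. In our terms the proof is as follows. For
odd $n$ the quotient is not orientable. For even $n\geqslant6$ its
tangent bundle restricts to $Y=\Gr_2(\R^6)$ as $TY\oplus(n-6)\gamma$.
The second summand is complex, and the first is not stably complex by
Corollary~\ref{test}(a).

2. We identify $N_m=\Gr_m(\C^{2m})$ with the space of Hermitian
operators $A$ on $\C^{2m}$ such that $A^2=1$ and
$\operatorname{tr}A=0$. The tangent space at $A$ consists of the
Hermitian operators which anticommute with $A$. Put $X_m=N_m/\pm$. For
odd $m$ this manifold is not orientable. The isomorphism
$\su(4)\cong\so(6)$ gives $X_2\cong\Gr_2(\R^6)$.

Let $m\geqslant4$ be even. The operators
\[
B_t=\begin{pmatrix}\cos t&\sin t\\ \sin t&-\cos t\end{pmatrix}
\otimes 1_{m-2}\in N_{m-2}
\]
satisfy $B_{t+\pi}=-B_t$. So the formula $(A,t)\mapsto A\oplus B_t$
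defines a map
\[
f\colon W=N_2\times_{\Z/2}S^1\longrightarrow X_m\;.
\]
The decomposition of operators into blocks gives
\[
T_{A\oplus B_t}N_m=T_AN_2\oplus T_{B_t}N_{m-2}\oplus
\{C\in\Hom(\C^{2m-4},\C^4)\;:\;AC+CB_t=0\}\;.
\]
The covering involution acts on tangent vectors by $v\mapsto-v$, so
this decomposition descends to $f^*TX_m$. The third summand is a
complex vector bundle. The second is pulled back from a bundle over
$\R P^1$. That bundle is orientable because $X_{m-2}$ is, and so it is
trivial. The first summand is the pull-back of $TX_2$, which is not
stably complex by Proposition~\ref{indices} and
Corollary~\ref{test}(c). Hence $X_m$ is not stably complex for any
$m\geqslant1$.

3. The space $N=SO(4m)/U(2m)$ is a component of the space of orthogonal
complex structures on $\R^{4m}=\C^{2m}$. Its tangent space at $J$
consists of the skew-symmetric real operators which anticommute with
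$J$. The formula $A\mapsto iA$ embeds $N_m$ in such a component, and so
embeds $X_m$ in $N/\pm$. The tangent space at $iA$ is the sum of its
complex linear part, which is tangent to $N_m$, and its antilinear
part. The map $v\mapsto iv$ is a complex structure on the antilinear
part, and it commutes with $v\mapsto-v$. Thus $X_m$ has a complex
normal bundle in $N/\pm$, and the result follows from case 2.

4. Let $N=Sp(n)/U(n)$. For $n=1$ the quotient is $\R P^2$, so let
$n\geqslant2$. Denote by $S$ the tautological bundle and by
$x_1,\ldots,x_n$ the Chern roots of $S^*$, and put $h=c_1(S^*)$. The
ring $H^*(N;\Z)$ is torsion free and is generated by the Chern classes
of $S$. The covering involution pulls $S$ back to
$S^\perp\cong S^*$, so it acts on $H^{2i}(N;\Z)$ by $(-1)^i$. Since
$S\oplus S^*$ is trivial, we have $\sum x_i^2=0$. Therefore
\[
p_1(N)=\sum_{i\leqslant k}(x_i+x_k)^2=(n+2)\sum_i x_i^2+h^2=h^2\;.
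\]
Suppose that $N/\pm$ has a stable complex structure, and let $E$ be its
pull-back to $N$. The Chern classes of $E$ are invariant under the
involution, so $c_1(E)=c_3(E)=0$ and $-2c_2(E)=p_1(N)=h^2$. Restrict
$E$ to $Q=Sp(2)/U(2)\subset N$. This is the three-dimensional quadric,
with $h^3[Q]=2$ and $c_1(Q)=3h$. On $Q$ we have $\ch(E-\rk E)=h^2/2$,
and hence
\[
\big\langle\ch(E-\rk E)\td(Q),[Q]\big\rangle=
\Big\langle\frac{h^2}{2}\cdot\frac{3h}{2},[Q]\Big\rangle=\frac32\;.
\]
By the index theorem this number must be an integer, a contradiction.
\end{proof}

\section{The classification}

For the simply connected spaces of inner type we use the following
known result.

\begin{thm}[\cite{GMS}, \cite{MS}]\label{inner}
An irreducible simply connected compact symmetric space of inner type
is stably complex if and only if it is Hermitian symmetric or a sphere.
\end{thm}

One exceptional space of outer type is left. The positive statements
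in the next lemma are known, see~\cite{SW} and~\cite{Ta}. We include
the short proof.

\begin{lem}\label{g36}
The space $\oGr_3(\R^6)$ is stably parallelizable. Among the other
symmetric spaces covered by it, $\Gr_3(\R^6)$ is the only stably
complex one.
\end{lem}
\begin{proof}
Over $\Gr_3(\R^6)$ the bundle
$(\gamma\otimes\gamma^\perp)\oplus\Lambda^2\gamma\oplus\Lambda^2\gamma^\perp
\cong\Lambda^2\R^6$ is trivial. Put
$\lambda=\det\gamma\cong\det\gamma^\perp$. As $\gamma$ and
$\gamma^\perp$ have rank $3$, we get
\[
\Lambda^2\gamma\oplus\Lambda^2\gamma^\perp\cong
(\gamma\oplus\gamma^\perp)\otimes\lambda\cong6\lambda\;.
\]
This bundle is complex, and it becomes trivial on $\oGr_3(\R^6)$.

The group of components of the normalizer of $SO(3)\times SO(3)$ in
$SO(6)$ is cyclic of order $4$. It is generated by the block matrix
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The
subgroup of order $2$ gives $\Gr_3(\R^6)$. The generator acts on the
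tangent space, which is the space of $3\times3$ matrices, by
transposition. This map has determinant $-1$, so the remaining
quotient is not orientable.
\end{proof}

\begin{thm}\label{sc}
A simply connected compact symmetric space is stably complex if and
only if each of its irreducible factors is a Hermitian symmetric space,
a sphere, a simple Lie group or $SU(4)/SO(4)$.
\end{thm}
\begin{proof}
The space is the product of its irreducible factors, so we may assume
that it is irreducible. Hermitian symmetric spaces are complex.
Spheres, Lie groups and, by Lemma~\ref{g36}, the space $SU(4)/SO(4)$
are stably parallelizable. All other spaces are excluded by
Theorems~\ref{outer} and~\ref{inner}.
\end{proof}

\begin{thm}\label{irr}
An irreducible symmetric space of compact type, not necessarily simply
connected, is stably complex if and only if it is one of the following:
\begin{itemize}
\item a Hermitian symmetric space;
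\item a compact connected Lie group with simple Lie algebra;
\item a sphere or an odd-dimensional real projective space;
\item $\oGr_3(\R^6)$ or $\Gr_3(\R^6)$.
\end{itemize}
\end{thm}
\begin{proof}
Write the space as $X=G/K'$ with $G$ simply connected, and let $K$ be
the identity component of $K'$. If $X$ is stably complex, then its
universal covering $G/K$ is one of the spaces of Theorem~\ref{sc}, and
$K'$ lies in the normalizer of $K$. If $G/K$ is a Lie group, then $X$
is its quotient by a central subgroup, and is parallelizable. If
$G/K=S^n$, then $X$ is $S^n$ or $\R P^n$. The stable tangent bundle of
$\R P^n$ is $(n+1)\gamma$, which is complex for odd $n$ and
non-orientable for even $n$. The remaining cases are settled by
Theorem~\ref{quot} and Lemma~\ref{g36}.
\end{proof}

\section{Some applications}

\subsection{Almost complex structures.}

\begin{thm}\label{ac}
An irreducible symmetric space of compact type admits an almost complex
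structure if and only if it is a Hermitian symmetric space, the sphere
$S^6$, or a Lie group of even dimension.
\end{thm}
\begin{proof}
The two Grassmannians in Theorem~\ref{irr} have dimension $9$. So the
even-dimensional spaces in that theorem are Hermitian symmetric spaces,
Lie groups and spheres. The spaces of the first two kinds are almost
complex. The almost complex spheres are $S^2=\C P^1$ and
$S^6$, see~\cite{BS}.
\end{proof}

\begin{rem}
Compact Lie groups of even dimension carry complex
structures~\cite{Sam}. Therefore an irreducible symmetric space of
compact type, other than $S^6$, is diffeomorphic to a complex manifold
if and only if it is Hermitian symmetric or a Lie group of even
dimension.
\end{rem}

\begin{ex}
The manifolds $SU(6)/Sp(3)$, $SU(6)/SO(6)$, $E_6/F_4$ and $E_6/PSp(4)$
have dimensions $14$, $20$, $26$ and $42$. None of them is almost
complex, and neither is its product with any other manifold.
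\end{ex}

\begin{cor}
A simply connected compact symmetric space with zero Euler
characteristic is almost complex if and only if it has even dimension
and its irreducible factors are as in Theorem~\ref{sc}.
\end{cor}
\begin{proof}
The conditions are necessary by Theorem~\ref{sc}. If they hold, the
space is a product $N\times P$, where $N$ is Hermitian symmetric or a
point and $P$ is stably parallelizable, of even dimension $2d$. As
$\chi(N)>0$, we have $\chi(P)=0$. By~\cite[Theorem~1.7]{Th}, a closed
oriented manifold of dimension $2d$ is almost complex if it has a
stable complex structure whose Chern class $c_d$ is equal to the Euler
class. The trivial stable complex structure on $P$ has this property.
\end{proof}

\subsection{Contact structures.}

\begin{cor}
A simply connected compact symmetric space of odd dimension carries a
contact structure if and only if its irreducible factors are as in
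Theorem~\ref{sc}. An irreducible symmetric space of compact type and odd
dimension carries a cooriented contact structure if and only if it is a
sphere, a real projective space, a Lie group, $\oGr_3(\R^6)$ or
$\Gr_3(\R^6)$.
\end{cor}
\begin{proof}
On a simply connected manifold every contact structure is
coorientable. By the theorem of Borman, Eliashberg and
Murphy~\cite{BEM}, a closed manifold $M^{2n+1}$ carries a cooriented
contact structure if and only if its structure group reduces to $U(n)$,
that is, if and only if $TM\oplus\R$ is complex. The space
$SO(2k)/U(k)$ is the fibre of a bundle $SO(2k+2)/U(k+1)\to S^{2k}$.
Hence the inclusion $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected. By
obstruction theory, $TM\oplus\R$ is complex exactly when $M$ is stably
complex. It remains to apply Theorems~\ref{sc} and~\ref{irr}.
\end{proof}

\end{document}
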